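\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[margin=28mm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newtheorem{ex}{Example}
\newtheorem{defn}{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\f}{\bm{f}}
\newcommand{\g}{\bm{g}}
\newcommand{\bu}{\bm{u}}
\newcommand{\bv}{\bm{v}}
\newcommand{\bw}{\bm{w}}
\newcommand{\bx}{\bm{x}}
\newcommand{\by}{\bm{y}}
\newcommand{\bX}{\bm{X}}
\newcommand{\bY}{\bm{Y}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\trdeg}{trdeg}

\begin{document}

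\title{Algebraic independence of entire functions generated by the arithmetic-geometric mean}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $(a_k,b_k)$ be Gauss's arithmetic-geometric mean iteration with algebraic initial values. We prove that the values of $F(x)=\sum(a_k^2-b_k^2)x^k$ and of all its derivatives at all nonzero algebraic numbers are algebraically independent, and we determine all the relations for a two-variable extension of $F$. The case of the two numbers $F(1),F(2)$ is Chudnovsky's theorem on $\pi$ and $\Gamma(1/4)$. For the proof we extend Mahler's method to orbits whose degree over $\Q$ grows exponentially. This also gives the analogue of Nishioka's theorem for Mahler systems with modular coefficients. The results hold both over $\C$ and $p$-adically.
\end{abstract}

\section{Introduction and the results}\label{sec:1}
The strongest arithmetic property that an entire function with algebraic Taylor coefficients can have is that its values and derivatives at all nonzero algebraic points are algebraically independent. Mahler's method is the main source of such functions. We begin with the notation needed to describe them.

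Throughout, $p$ is $\infty$ or a prime number, $\C_\infty=\C$, and for a prime $p$ the field $\C_p$ is the completion of an algebraic closure of $\Q_p$. Its absolute value is $|\cdot|_p$. We embed the field $\Qbar\subset\C$ of algebraic numbers in $\C_p$ once and for all. A sequence $\{s_k\}_{k\geq0}$ in $\Qbar^\times$ with $|s_k|_p^{1/k}\to0$ generates the entire functions
\[
F(x)=\sum_{k=0}^\infty s_kx^k,\qquad G(y)=\prod_{k=0}^\infty(1-s_ky),\qquad
\Theta(x,y)=\sum_{k=0}^\infty s_kx^k\prod_{j\neq k}(1-s_jy).
\]
They are related by $\Theta(x,0)=F(x)$ and $\Theta(1,y)=-G'(y)$. Let $N_\beta$ be the order of $G$ at $\beta$, and let $\VV$ be the family formed by the numbers
\[
\frac{\partial^{l+m}\Theta}{\partial x^l\partial y^m}(\alpha,\beta)\quad(\alpha\in\Qbar^\times,\ \beta\in\Qbar,\ l\geq0,\ m\geq N_\beta),\qquad
G^{(N_\beta)}(\beta)\quad(\beta\in\Qbar^\times).
\]
In the next two theorems $p=\infty$, and $a$ is an algebraic number with $0<|a|<1$.

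\begin{thm}[Nishioka \cite{N1996}]
If $s_k=a^{d^k}$ with an integer $d\geq2$, then the numbers $F^{(l)}(\alpha)$ $(\alpha\in\Qbar^\times,\ l\geq0)$ are algebraically independent.
\end{thm}

Tanaka (see \cite{T1996}) replaced $d^k$ by linear recurrences. Ide introduced $\Theta$ and proved the following theorem, together with a $p$-adic version.

\begin{thm}[Ide \cite{Ide}]\label{thm:Ide}
Let $s_k=a^{R_k}$, where $\{R_k\}$ is a nonzero linear recurrence of nonnegative integers, with nonnegative integer coefficients, which is not a geometric progression. Suppose that its characteristic polynomial does not vanish at $0,\pm1$, and that no quotient of two distinct roots is a root of unity. Then $\VV$ is algebraically independent.
\end{thm}

None of these numbers is known to be a classical constant, and this is a familiar limitation of Mahler's method over $\Q$. Mahler \cite{Mahler} hoped to apply his method to the modular equations. The surveys \cite{Fernandes,Pellarin} observe that periods such as $\pi$ seem to lie outside its scope, whereas Denis reached their analogues in positive characteristic. The obstacle is that a modular equation is an algebraic correspondence rather than a map, so the orbit of an algebraic point leaves every number field. The main results on periods and modular values \cite{BDGP,Chud,Nest} were obtained in other ways. We recall one of them.

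\begin{thm}[Chudnovsky {\cite[Chapter 7]{Chud}}]\label{thm:Chud}
Let $\omega$ be a nonzero period of a Weierstrass function with algebraic invariants, and $\eta$ the associated quasi-period. Then $\pi/\omega$ and $\eta/\omega$ are algebraically independent. In particular, so are $\pi$ and $\Gamma(1/4)$.
\end{thm}

Our aim is to overcome this obstacle, and to obtain a result of the strength of Theorem \ref{thm:Ide} for a function whose values involve periods. Let $a_k,b_k$ be algebraic numbers with
\begin{equation}\label{eq:agm}
a_{k+1}=\frac{a_k+b_k}{2},\qquad b_{k+1}^2=a_kb_k\qquad(k\geq0).
\end{equation}
We impose the following condition.
\begin{itemize}
\item[(A)$_p$] We have $a_0^2\neq b_0^2$, and $a_k,b_k$ converge in $\C_p$ to a common limit $M\neq0$.
\end{itemize}
For $p=\infty$ it holds if $a_0>b_0>0$ and all $b_k>0$. For a prime $p$ it holds, for instance, if $a_0=1$, $b_0=1+8p$ and $b_{k+1}$ is the square root nearest to $a_{k+1}$. From now on we put
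\[
s_k:=a_k^2-b_k^2 .
\]
Since $s_k^2=16a_{k+1}^2s_{k+1}$, the $s_k$ are nonzero and $-\log|s_k|_p\asymp2^k$ for large $k$. So $F,G,\Theta$ are entire.

There is one elementary relation. The forms
\[
R_1(A,B)=\tfrac23(2A-B),\qquad R_2(A,B)=\tfrac{16}{15}(A^2-AB+B^2)
\]
satisfy $R_m(a_k^2,b_k^2)-R_m(a_{k+1}^2,b_{k+1}^2)=s_k^m$, whence
\begin{equation}\label{eq:telescope}
\sum_{k=0}^\infty s_k=R_1(a_0^2,b_0^2)-\frac23M^2,\qquad
\sum_{k=0}^\infty s_k^2=R_2(a_0^2,b_0^2)-\frac{16}{15}M^4 .
\end{equation}
Therefore $\frac{\partial\Theta}{\partial y}(1,0)=\sum s_k^2-(\sum s_k)^2$ is a polynomial of degree exactly $2$ in $\Theta(1,0)=\sum s_k$, with algebraic coefficients. Our main theorem says that there is no other relation.

\begin{thm}\label{thm:main}
Let $p$ be $\infty$ or a prime number, and suppose that {\rm(A)}$_p$ holds. Then the family $\VV$, with the single member $\frac{\partial\Theta}{\partial y}(1,0)$ removed, is algebraically independent over $\Q$.
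\end{thm}

\begin{cor}\label{cor:F}
Under {\rm(A)}$_p$, the numbers $F^{(l)}(\alpha)$ $(\alpha\in\Qbar^\times,\ l\geq0)$ and $G^{(m)}(\beta)$ $(\beta\in\Qbar^\times,\ m\geq N_\beta)$, taken together, are algebraically independent over $\Q$.
\end{cor}

In Theorem \ref{thm:main} we may remove $\Theta(1,0)$ instead. This gives a function with no exception at all.

\begin{cor}
Suppose that {\rm(A)}$_p$ holds and that the $s_k$ are distinct, as they are in the positive real case. Put $\Xi=\partial\Theta/\partial y$. Then the numbers
\[
\frac{\partial^{l+m}\Xi}{\partial x^l\partial y^m}(\alpha,\beta)\qquad(\alpha\in\Qbar^\times,\ \beta\in\Qbar,\ l\geq0,\ m\geq0)
\]
are algebraically independent over $\Q$.
\end{cor}

\begin{ex}
Let $p=\infty$, $1=a_0>b_0>0$ and $b_k>0$. Let $K,E$ be the complete elliptic integrals of modulus $\sqrt{1-b_0^2}$. The formulae of Gauss and Legendre \cite{BB} read $M=\pi/(2K)$ and $F(2)=2(1-E/K)$. So the independence of the two numbers $F(1),F(2)$ is that of $K/\pi$ and $E/\pi$, which is Theorem \ref{thm:Chud} for this modulus. For $b_0=1/\sqrt2$ we have
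\[
F(1)=1-\frac{8\pi^3}{3\,\Gamma(1/4)^4},\qquad F(2)=1-\frac{8\pi^2}{\Gamma(1/4)^4}.
\]
Hence $\pi$, $\Gamma(1/4)$, all the other numbers $F^{(l)}(\alpha)$, and all the nonzero products $\prod(1-\beta s_k)$ with $\beta\in\Qbar^\times$ are algebraically independent.
\end{ex}

We shall obtain Theorem \ref{thm:main} from a statement about $H(x,y):=\sum_{k\geq0}s_kx^k/(1-s_ky)$.

\begin{thm}\label{thm:main2}
Suppose that {\rm(A)}$_p$ holds, and let $\mathcal B=\Qbar\setminus\{s_k^{-1}\}_{k\geq0}$. Then $M$, the numbers $G(\beta)$ $(\beta\in\mathcal B,\ \beta\neq0)$, and the numbers
\[
\frac{\partial^{l+m}H}{\partial x^l\partial y^m}(\alpha,\beta)\qquad(\alpha\in\Qbar^\times,\ \beta\in\mathcal B,\ l\geq0,\ m\geq0)
\]
other than $H(1,0)$ and $\frac{\partial H}{\partial y}(1,0)$, taken together, are algebraically independent over $\Q$.
\end{thm}

The method is not tied to \eqref{eq:agm}. Let $T\in\Qbar[[z]]$ be algebraic over $\Qbar(z)$, of order $d\geq2$ at $0$. Let $A$ be an invertible $m\times m$ matrix with entries in $\Qbar((z))$ that are algebraic over $\Qbar(z)$. Let $\f={}^t(f_1,\ldots,f_m)\in\Qbar[[z]]^m$ satisfy
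\begin{equation}\label{eq:system}
\f(z)=A(z)\f(T(z)).
\end{equation}
Let $U\subset\C_p$ be a punctured disc about $0$ in which $T,A,\f$ converge and $0<|T(z)|_p\leq|z|_p/2$. We shall see that such a disc exists.

\begin{thm}\label{thm:general}
Let $\alpha_0\in U$ be algebraic and put $\alpha_{k+1}=T(\alpha_k)$. Let $K_k$ be the number field generated by $\alpha_j$ and the entries of $A(\alpha_j)$ for $j\leq k$, and let $h$ be the absolute logarithmic Weil height. Suppose that $\det A(\alpha_k)\neq0$ for all $k$ and that
\begin{equation}\label{eq:growth}
[K_k:\Q]\,\bigl(1+\max_{j\leq k}h(\alpha_j)\bigr)\leq d^{\,k+o(k)} .
\end{equation}
Then $\trdeg_\Q\Q(\f(\alpha_0))=\trdeg_{\Qbar(z)}\Qbar(z)(\f(z))$.
\end{thm}

For $T=z^d$ and rational $A$ this is Nishioka's theorem \cite{N1990}. In that case the degree in \eqref{eq:growth} is bounded and the height is about $d^k$. Modular equations lie at the other extreme, with degree about $d^k$ and height $O(k)$. Let $J(q)=q^{-1}+744+\cdots$ be the modular invariant.

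\begin{cor}\label{cor:modular}
Let $d\geq2$, and let $A(q)$ be an invertible matrix of modular functions for some $\Gamma_1(N)$, with algebraic Fourier coefficients. Let $\f\in\Qbar[[q]]^m$ satisfy $\f(q)=A(q)\f(q^d)$, and continue $\f$ from a neighbourhood of $0$ by this equation. Let $q_0\in\C_p$, $0<|q_0|_p<1$, be such that $J(q_0)$ is algebraic and $A(q_0^{d^k})$ is defined and invertible for all $k\geq0$. Then
\[
\trdeg_\Q\Q(\f(q_0))=\trdeg_{\Qbar(J)}\Qbar(J)(\f(q)).
\]
\end{cor}

\begin{rem}
The proofs use no earlier transcendence theorem, no algebraic independence criterion and no differential equation. On the other hand, they do not reach the nome $q_0$ itself. Thus our results do not contain Nesterenko's theorem \cite{Nest} on $\pi,e^\pi,\Gamma(1/4)$.
\end{rem}

\begin{rem}
Non-monomial transformations were studied by Becker \cite{Becker}, T\"opfer \cite{Topfer} and Zorin \cite{Zorin}, under inequalities between the order of $T$ and the degrees in the equations. We know of no earlier algebraic independence result in Mahler's method that applies to a modular equation. Andr\'e \cite{Andre} gave a different proof of Theorem \ref{thm:Chud} using $G$-functions.

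We borrow several ideas. The coefficients of a relation transported along the orbit are treated as new variables in the work of Kubota \cite{Kubota}, Loxton and van der Poorten \cite{LvdP}, Nishioka \cite{N1996}, Ide \cite{Ide}, and Adamczewski and Faverjon \cite{AF}. Degrees and heights along an isogeny orbit are a main ingredient of \cite{BDGP}. The new difficulty is that the auxiliary polynomial must now vary with $k$ and have very small height. We deal with it in Section \ref{sec:3.4}.
\end{rem}

Section \ref{sec:2} derives Theorem \ref{thm:main} from Theorem \ref{thm:main2}. Section \ref{sec:3} proves a vanishing theorem and a criterion for points of growing degree, and deduces Theorem \ref{thm:general} and Corollary \ref{cor:modular}. In Section \ref{sec:4} we find the algebraic solutions of the functional equations attached to \eqref{eq:agm} and prove Theorem \ref{thm:main2}.

\section{Proof of Theorem \ref{thm:main}}\label{sec:2}
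We assume Theorem \ref{thm:main2}. As in \cite[Section 2]{Ide}, we avoid the zeros of $G$ by discarding the first terms of the sequence.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\alpha$ run over a finite subset of $\Qbar^\times$ containing $1$, let $\beta$ run over a finite subset of $\Qbar$ containing $0$, and let $L\geq1$. Let $\Sigma$ be the subfamily of $\VV$ given by these $\alpha,\beta$, with $l\leq L$ and $N_\beta\leq m\leq N_\beta+L$, including the $G^{(N_\beta)}(\beta)$ for $\beta\ne0$. In view of the relation following \eqref{eq:telescope}, it suffices to show that $\Qbar(\Sigma)$ has transcendence degree at least $\sharp\Sigma-1$.

Choose $k_0$ with $s_k\beta\neq1$ for all $k\geq k_0$ and all our $\beta$. Let $\widetilde G,\widetilde H$ be the functions generated by $\{s_{k+k_0}\}_{k\ge0}$. Then
\begin{equation}\label{eq:shift}
G=Q(y)\widetilde G,\qquad \Theta-V(x,y)\widetilde G=x^{k_0}Q(y)\widetilde G\widetilde H,
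\end{equation}
where
\[
Q=\prod_{k<k_0}(1-s_ky),\qquad V=\sum_{k<k_0}\frac{s_kx^kQ}{1-s_ky}.
\]
At $y=\beta$ the polynomial $Q$ has order exactly $N_\beta$, and the polynomial $V$ has order at least $N_\beta-1$.

Since $G'(y)=-\Theta(1,y)$ and $G(0)=1$, the field $\Qbar(\Sigma)$ contains the Taylor coefficients of $G$ at $\beta$ up to order $N_\beta+L+1$. Hence it contains those of $\widetilde G$ up to order $L+1$. It therefore contains the Taylor coefficients at $(\alpha,\beta)$ of $\Theta-V\widetilde G$ up to order $L$ in $x$ and $N_\beta+L$ in $y$; those of order less than $N_\beta$ in $y$ vanish by \eqref{eq:shift}.

Dividing by $x^{k_0}Q\widetilde G$, we see that $\Qbar(\Sigma)$ contains $\frac{\partial^{l+m}\widetilde H}{\partial x^l\partial y^m}(\alpha,\beta)$ for $l,m\leq L$. Together with the $\widetilde G(\beta)$, $\beta\neq0$, these are $\sharp\Sigma$ numbers. By \eqref{eq:telescope} the field also contains $M^2$. By Theorem \ref{thm:main2} for the shifted sequence, removing two of these numbers and adding $M^2$ gives an algebraically independent family.
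\end{proof}

\section{Mahler functions for algebraic transformations}\label{sec:3}
\subsection{The transformation $\sigma$}
Let $\PP$ be the algebraically closed field of formal Puiseux series in $z$ over $\C$, with valuation $\ord$. The order of a vector or matrix is the least order of its entries. Let $T\in\Qbar[[z]]$ be algebraic of order $d\geq2$. After choosing a logarithm of its leading coefficient, we obtain a $\C$-linear field endomorphism
\[
\sigma:\PP\to\PP,\qquad f(z)\mapsto f(T(z)),\qquad \ord\sigma f=d\ord f .
\]

For Theorem \ref{thm:main2} we need series that depend on further variables $\bv=(v_1,\ldots,v_e)$. For Theorem \ref{thm:general} the case $e=0$ is enough. If $P$ is a polynomial over $\Qbar$, let $\|P\|$ be the sum of the houses of its coefficients. (The house of an algebraic number is the largest modulus of its complex conjugates.)

\begin{defn}
A series $\sum_{j\geq0}g_j(\bv)z^j\in\Qbar[\bv][[z]]$ is \emph{tame} if its coefficients lie in a number field and there is a positive integer $\Delta$ such that, for all $j$, the polynomial $\Delta^{j+1}g_j$ has integral coefficients, $\deg g_j\leq\Delta(j+1)$ and $\|g_j\|\leq\Delta^{j+1}$.
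\end{defn}

Tame series form a ring. They converge in $\C_p$ when $\bv$ is bounded and $z$ is close to $0$.

Fix $\bw=(w_1,\ldots,w_e)\in\C[[z]]^e$ whose constant terms are algebraically independent over $\Q$. The substitution $\bv=\bw$ embeds $\Qbar[\bv][[z]]$ in $\PP$, and we regard tame series as elements of $\PP$ in this way. Let $\FF$ and $\FF_0$ be the algebraic closures in $\PP$ of $\C(z,\bw)$ and $\Q(z,\bw)$. For $\g=(g_1,\ldots,g_R)$ we consider two conditions.
\begin{itemize}
\item[(I)] Each $\sigma w_i$ lies in $\FF$, and there is a constant $c$ with $\ord P(z,\bw)\leq(2+\deg P)^c$ for every nonzero $P\in\C[z,\bv]$.
\item[(II)] The $g_i$ are tame and linearly independent over $\FF_0$, and they lie in a finite-dimensional $\FF$-subspace of $\PP$ that is stable under $\sigma$.
\end{itemize}
Under (I) we have $\sigma\FF=\FF$. Indeed, $\sigma\FF\subset\FF$, and both fields are algebraically closed with the same finite transcendence degree over $\C$.

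Next let $k$ run over an infinite set of positive integers. Let $z_k\in\Qbar^\times$, $\bv_k\in\Qbar^e$ and $\by_k=(y_{1k},\ldots,y_{Rk})\in\Qbar^R\setminus\{0\}$, and suppose that $\lambda_k:=-\log|z_k|_p\to\infty$.

\begin{defn}
A positive quantity depending on $k$ is \emph{small} if, for each $\epsilon>0$, it is at most $\lambda_k^\epsilon$ for all large $k$. For a nonzero polynomial $Q$ over $\Z$ put $t(Q)=\deg Q+\log\|Q\|$. A sequence of points $\bx_k$ is \emph{free} if there is $\epsilon>0$ such that, for all large $k$, no nonzero $Q$ over $\Z$ with $t(Q)\leq\lambda_k^\epsilon$ vanishes at $\bx_k$.
\end{defn}

Finite sums and products of small quantities are small. Subsequences of a free sequence are free. If a sequence is not free, then along a subsequence there are nonzero $Q_k$ with $Q_k(\bx_k)=0$ and $t(Q_k)$ small. Writing $h(\bx)$ for the height of the projective point $(1:\bx)$, we consider two more conditions.
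\begin{itemize}
\item[(III)] The $\bv_k$ are bounded in $\C_p^e$, and $[\Q(z_k,\bv_k,\by_k):\Q]\,(1+h(z_k,\bv_k,\by_k))/\lambda_k$ is small.
\item[(IV)] The sequence $(z_k,\bv_k)$ is free.
\end{itemize}
If $e=0$, then (I) is trivial. So is (IV), because a nonzero root $z$ of a nonzero polynomial $Q$ over $\Z$ satisfies $|z|_p\geq1/\|Q\|$.

\subsection{A vanishing theorem}
In this subsection we assume (I). The \emph{size} of $\eta\in\FF$ is the least total degree of a nonzero $Q\in\C[z,\bv,Y]$ with $Q(z,\bw,\eta)=0$. The letter $c$ denotes constants that do not depend on the elements considered.

\begin{lem}\label{lem:size}
If $\eta,\eta'\in\FF$ have size at most $\delta$, where $\delta\geq2$, then $\eta\pm\eta'$, $\eta\eta'$ and $\sigma\eta$ have size at most $\delta^c$. If $\eta\neq0$, then $\eta^{-1}$ has size at most $\delta$, and $|\ord\eta|\leq\delta^c$.
\end{lem}

\begin{proof}
By (I), the series $z,w_1,\ldots,w_e$ are algebraically independent over $\C$. The claims on sums and products follow by taking resultants, and the claim on the inverse is clear. In the equation $Q(z,\bw,\eta)=0$, viewed as a polynomial equation in $\eta$, two nonzero terms have the same order. So (I) bounds $|\ord\eta|$.

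Finally, $\sigma\eta$ is a root of the nonzero polynomial $Q(\sigma z,\sigma\bw,Y)$, whose coefficients lie in a fixed finite extension of $\C(z,\bw)$. Its norm to $\C(z,\bw)[Y]$ is the determinant of $Q$ evaluated at fixed commuting matrices. After clearing denominators, it has total degree $O(\delta)$.
\end{proof}

The next lemma is in the spirit of Shidlovskii's lemma and of Nishioka's zero estimate \cite{Nzero}. We need algebraic coefficients of unbounded degree, but any polynomial bound is enough.

\begin{lem}\label{lem:zero}
Suppose that $g_1,\ldots,g_R$ lie in a finite-dimensional $\sigma$-stable $\FF$-subspace of $\PP$. Then there is $c$ with the following property. If $\eta_1,\ldots,\eta_R\in\FF$ have size at most $\delta$, where $\delta\geq2$, then $\sum\eta_ig_i$ is zero or has order at most $\delta^c$.
\end{lem}

\begin{proof}
Let $\f$ be a column vector whose $n$ entries form a basis of the subspace. Then $\sigma\f=B\f$, and $B\in GL_n(\FF)$ because $\sigma\FF=\FF$. Call $r\geq1$ \emph{bad} if, for every $\nu$, there are $\delta\geq2$ and an $r\times n$ matrix $Y$ over $\FF$ of rank $r$, with entries of size at most $\delta$, such that $\ord Y\f\geq\delta^\nu$. By Lemma \ref{lem:size} it suffices to prove that $1$ is not bad. Suppose that it is, and let $r\leq n$ be the largest bad integer.

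Take such a matrix $Y$ with $\nu$ large. Multiply it on the left by the inverse of an $r\times r$ submatrix whose determinant has the least order. Then $Y$ contains the identity matrix, and $\ord Y\geq0$ by Cramer's rule. By Lemma \ref{lem:size}, the entries of the new $Y$ and of $\sigma(Y)B$ have size at most $\delta^c$, and $\ord Y\f\geq\delta^\nu-\delta^c$.

We have $\sigma(Y)B\f=\sigma(Y\f)$, and this vector has order $d\ord Y\f$. Since $r+1$ is not bad, for large $\nu$ each row of $\sigma(Y)B$ lies in the row space of $Y$. So $\sigma(Y)B=VY$ with an $r\times r$ matrix $V$, that is, $\sigma(Y)=VYB^{-1}$. Looking at the columns where $\sigma(Y)$ is the identity, we find that $V$ is invertible and that $V^{-1}$ is a submatrix of $YB^{-1}$. Hence $\ord V^{-1}\geq\ord B^{-1}$.

Now $Y\f=V^{-1}\sigma(Y\f)$ gives
\[
\ord Y\f\geq d\ord Y\f+\ord B^{-1}.
\]
As $Y\f\neq0$ and $d\geq2$, this bounds $\ord Y\f$ independently of $\nu$, a contradiction.
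\end{proof}

\subsection{Criteria for independence}
The following criterion for values is the core of the paper.

\begin{thm}\label{thm:criterion}
Suppose that {\rm(I)--(IV)} hold. Then, for all large $k$,
\[
\sum_{i=1}^Ry_{ik}\,g_i(z_k,\bv_k)\neq0 .
\]
\end{thm}

Its proof occupies the next subsection. For the functions themselves we use a variant of the criteria of Kubota and Nishioka (compare \cite[Theorem 8]{Ide}). We include a proof because our base field is different.

\begin{lem}\label{lem:KO}
Let $\LL$ be a $\sigma$-stable field with $\C\subset\LL\subset\PP$. Let $\f\in\PP^n$ and $g_1,\ldots,g_m\in\PP^\times$ satisfy
\[
\sigma\f=\Gamma\f+\bm b,\qquad\sigma g_j=e_jg_j,
\]
where $\Gamma\in GL_n(\C)$ is lower triangular, $\bm b\in\LL^n$ and $e_j\in\LL$. If the $f_i$ and $g_j$ are algebraically dependent over $\LL$, then $\LL$ contains a nontrivial $\C$-linear combination of the $f_i$, or a product $\prod g_j^{\nu_j}$ with integers $\nu_j$ not all zero.
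\end{lem}

\begin{proof}
We first note that
\begin{equation}\label{eq:const}
\text{every finite-dimensional $\sigma$-stable $\C$-subspace of $\PP$ is contained in $\C$.}
\end{equation}
Indeed, if $u\notin\C$ has constant term $u_0$, then the series $\sigma^j(u-u_0)$ have distinct orders.

Order the monomials lexicographically with $Y_m>\cdots>Y_1>X_n>\cdots>X_1$. Let $P(\bX,\bY)$ be a monic relation over $\LL$ whose leading monomial $\bX^\mu\bY^\nu$ is as low as possible. Let $\bm\gamma$ be the diagonal of $\Gamma$. Applying $\sigma$ and using minimality, we get
\[
P^\sigma(\Gamma\bX+\bm b,\,e_1Y_1,\ldots,e_mY_m)=\bm\gamma^\mu\bm e^\nu P(\bX,\bY).
\]
Suppose that $\bY^{\nu'}$ occurs in $P$ for some $\nu'\neq\nu$, and let $u\bX^{\mu'}$ be the leading term of its coefficient. The identity shows that $\sigma$ multiplies $u\g^{\nu'-\nu}$ by the constant $\bm\gamma^{\mu-\mu'}$. So $\g^{\nu'-\nu}\in\LL$ by \eqref{eq:const}.

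Otherwise $\nu=0$ by minimality, and $P=P(\bX)$ has some total degree $N\geq1$ and satisfies $P^\sigma(\Gamma\bX+\bm b)=\bm\gamma^\mu P(\bX)$. Its coefficients of degree $N$ span a $\sigma$-stable $\C$-space, so they lie in $\C$. By the chain rule, the values at $\f$ of the partial derivatives of $P$ of order $N-1$ also span a $\sigma$-stable $\C$-space, so they too lie in $\C$. One of these values is a nontrivial $\C$-linear combination of the $f_i$ plus an element of $\LL$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:criterion}}\label{sec:3.4}
Suppose that the sum vanishes for infinitely many $k$. We pass to subsequences without further mention and take $k$ large. The polynomials and series below depend on $k$, but the constants $c_1,c_2,\ldots$ do not. After renumbering and dividing by the largest coordinate, we may assume that $y_{1k}=1$ and $|y_{ik}|_p\leq1$. This preserves (III).

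Choose a maximal subset $I\subset\{2,\ldots,R\}$ for which $(z_k,\bv_k,(y_{ik})_{i\in I})$ is free along some subsequence, and restrict $k$ to that subsequence. This is possible by (IV). Put $\bu_k=(\bv_k,(y_{ik})_{i\in I})$, and let $\bu=(u_1,\ldots,u_r)$ be the corresponding variables, which include $\bv$. The points $\bu_k$ are bounded in $\C_p^r$.

Let $K$ be a number field and $\Delta$ an integer that serve for all the $g_i$ in the definition of tameness. The sequence
\[
\bx_k:=(z_k/\Delta,\bu_k)
\]
is again free. Put $c_1=2\Delta^2$. For $E=\sum E_j(\bu)z^j$ define $\|E\|_*=\sum\|E_j\|c_1^{-j}$. This norm is submultiplicative.

The first step eliminates the coordinates of $\by_k$ outside $I$.

\begin{prop}\label{prop:norm}
There are a small integer $\ell\geq c_1$ and a series $E=\sum E_j(\bu)z^j\in\mathcal O_K[\bu][[z]]$ such that
\[
E_0\neq0,\qquad\deg E_j\leq\ell(j+1),\qquad\log\|E\|_*\leq\ell,\qquad E(\bx_k)=0 .
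\]
\end{prop}

\begin{proof}
For each $i$ there is a nonzero $Q_i\in\Z[z,\bu,Y]$ with $t(Q_i)$ small and $Q_i(z_k,\bu_k,y_{ik})=0$. For $i=1$ take $Y-1$. For $i\in I$ take $Y$ minus the corresponding variable. For the other $i$ use the maximality of $I$. By freeness, $Q_i$ has degree $n_i\geq1$ in $Y$. Let $q_i\in\Z[z,\bu]$ be its leading coefficient, and put $q=\prod q_i$.

The polynomials $\widetilde Q_i(Y_i)=q_i^{n_i-1}Q_i(Y_i/q_i)$ are monic. So
\[
\Z[z,\bu,X_1,\ldots,X_R][Y_1,\ldots,Y_R]/(\widetilde Q_1,\ldots,\widetilde Q_R)
\]
is a free $\Z[z,\bu,\bX]$-module, and its rank $\prod n_i$ is small. Let $D(z,\bu,\bX)$ be the determinant of multiplication by $\sum(q/q_i)Y_iX_i$ on this module. Computing in the monomial basis shows that $t(D)$ is small. We have
\begin{equation}\label{eq:D}
D=\prod_{\bm\eta}q\cdot(\eta_1X_1+\cdots+\eta_RX_R),
\end{equation}
where $\eta_i$ runs over the roots of $Q_i$, with multiplicity. After the specialization $(z,\bu)=(z_k,\bu_k)$, the form $q\sum y_{ik}X_i$ is an eigenvalue of the multiplication. Hence the series $E^\circ=D(z,\bu,\g(z,\bv))$ vanishes at $(z_k,\bu_k)$.

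We claim that $E^\circ$ is nonzero and that its order $o$ in $z$ is bounded by a small quantity. Substitute $\bw$ for $\bv$. For the other variables in $\bu$, substitute complex numbers $\bm\theta$ that are algebraically independent over the field generated by the coefficients of $\bw$. This does not decrease the order.

The $\eta_i$ now become elements of $\FF$ of small size that are algebraic over $\FF_0(\bm\theta)$, and $\eta_1=1$. The numbers $\bm\theta$ are algebraically independent over $\FF_0(\g)$, and $\FF_0$ is algebraically closed. So $\FF_0(\g)$ and the algebraic closure of $\FF_0(\bm\theta)$ are linearly disjoint over $\FF_0$ \cite[Chapter VIII, \S4]{Lang}. By (II), each $\sum\eta_ig_i$ is therefore nonzero. Its order has a small upper bound by Lemma \ref{lem:zero}, and so has the order of $q$ by (I). The claim follows from \eqref{eq:D}.

Finally put $E=z^{-o}D(\Delta z,\bu,\Delta\g(\Delta z,\bv))$. Since $D$ is homogeneous in $\bX$, we have $E_0\neq0$ and $E(\bx_k)=0$. The series $\Delta g_i(\Delta z,\bv)$ have integral coefficients and norm at most $c_1$. Hence $E$ has integral coefficients, and
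\[
\log\|E\|_*\leq\log\|D\|+(\deg D+o)\log c_1,\qquad\deg E_j\leq c_1(\deg D+o+j). \qedhere
\]
\end{proof}

The second step turns this analytic relation into a polynomial which is very small at $\bx_k$.

\begin{prop}\label{prop:aux}
Let $t\geq1$ be a small integer. Then there are a small integer $L$ and a nonzero $P\in\Z[z,\bu]$, of degree less than $L$ in each variable, such that
\[
\log\|P\|\leq(r+2)L,\qquad|P(\bx_k)|_p\leq\exp(-tL\lambda_k/3).
\]
\end{prop}

\begin{proof}
Put $B=(\ell+1)^r$, $W=2\ell B+1$ and $\tau=rB+Wt+1$. These integers are small. For an integer $L$ to be chosen, put $n=tL$ and $N=rBL+Wn$, so that $N+1\leq\tau L$.

\emph{Division by $E$.} Give the monomial $z^j\bu^\mu$ the weight $\sum_i(\ell+1)^{i-1}\mu_i-Wj$. The monomials of $E_0$ have distinct nonnegative weights. Let $\gamma\bu^\nu$ be the term of $E_0$ of greatest weight. For $j\geq1$, the monomials of $z^jE_j$ have weight at most $2\ell Bj-Wj<0$. So every monomial of $\gamma\bu^\nu-E$ has smaller weight than $\bu^\nu$.

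Define an $\mathcal O_K$-linear operator $\Lambda$ on the polynomials of degree less than $n$ in $z$ as follows. If a monomial $m$ is not divisible by $\bu^\nu$, let $\Lambda m=\gamma m$. Otherwise let $\Lambda m$ be $(m/\bu^\nu)(\gamma\bu^\nu-E)$ with all terms divisible by $z^n$ deleted. Even before this deletion, the norm $\|\cdot\|_*$ is multiplied by at most $\exp(\ell)$.

Let $P$ have degree less than $L$ in each variable. All monomials of $\Lambda^iP$ have weight at most $rBL$, and those divisible by $\bu^\nu$ have weight at most $rBL-i$. Every monomial of degree less than $n$ in $z$ has weight greater than $-Wn$. Hence no monomial of $\Lambda^NP$ is divisible by $\bu^\nu$.

A monomial $z^j\bu^\mu$ of $\Lambda^NP$ thus has $j<n$, $|\mu|\leq rBL+Wj\leq N$, and $\mu_i<\nu_i$ for some $i$. As $|\nu|\leq\ell$, there are at most $\ell(\tau L)^r$ such monomials. If $P$ is itself a monomial, the coefficients of $\Lambda^NP$ have house at most $c_1^n\exp(\ell N)\leq\exp(2\ell\tau L)$.

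\emph{Choice of $P$.} In an integral basis of $K$, the condition $\Lambda^NP=0$ is a system of $\mathcal M\leq[K:\Q]\ell\tau^rL^r$ linear equations over $\Z$ in $\mathcal N=L^{r+1}$ unknowns. Its coefficients are at most $\mathcal A=c_2\exp(2\ell\tau L)$ in modulus. If $\mathcal N\geq2\mathcal M$, Siegel's lemma \cite{BG} gives a nonzero integer solution with entries at most
\[
(\mathcal N\mathcal A)^{\mathcal M/(\mathcal N-\mathcal M)}\leq\exp(c_3\ell^2\tau^{r+1}).
\]
We may take $c_3$ to be an integer with $c_3\geq2[K:\Q]$. Choose $L=c_3\ell^2\tau^{r+1}$. Then $L$ is small, $\mathcal N\geq2\mathcal M$, and $\|P\|\leq L^{r+1}\exp(L)\leq\exp((r+2)L)$.

\emph{The upper bound.} By construction,
\[
\Lambda^{i+1}P=\gamma\Lambda^iP-C_iE-Z_i\qquad(0\leq i<N),
\]
where $C_i$ is a polynomial and $Z_i$ is the deleted part. We have $\|Z_i\|_*\leq\exp(\ell N)\|P\|$. Each monomial $z^j\bu^\mu$ of $Z_i$ has $j\geq n$ and $|\mu|\leq rBL+Wj\leq\tau j$. The $p$-adic absolute value of an algebraic integer is at most its house. Since $\bu_k$ is bounded and $\tau$ is small,
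\[
|Z_i(\bx_k)|_p\leq\|Z_i\|_*\sup_{j\geq n}\bigl(c_4^\tau|z_k|_p\bigr)^j\leq\|P\|\exp(\ell N-n\lambda_k/2).
\]
As $E(\bx_k)=0$ and $\Lambda^NP=0$, we have $P(\bx_k)=\sum_{i<N}\gamma^{-1-i}Z_i(\bx_k)$. Taking the norm of $\gamma$ to $\Q$ shows that $|\gamma|_p\geq\exp(-[K:\Q]\ell)$. So $\log|P(\bx_k)|_p$ is at most $-n\lambda_k/2$ plus a small quantity.
\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{thm:criterion}]
Put $\Omega_k=[\Q(\bx_k):\Q](1+h(\bx_k))$. By (III) there is a small integer $t>3(r+2)\Omega_k/\lambda_k$. Let $P$ be given by Proposition \ref{prop:aux}. If $P(\bx_k)\neq0$, then Liouville's inequality gives
\[
\log|P(\bx_k)|_p\geq-[\Q(\bx_k):\Q]\bigl(\log\|P\|+h(\bx_k)\deg P\bigr)\geq-(r+2)L\Omega_k,
\]
contrary to the upper bound. So $P(\bx_k)=0$. Since $t(P)$ is small, this contradicts the freeness of $\bx_k$.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:general} and Corollary \ref{cor:modular}}
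\begin{lem}\label{lem:tame}
Every solution $\f\in\Qbar[[z]]^m$ of \eqref{eq:system} is tame.
\end{lem}

\begin{proof}
Choose $N$ so that $\widetilde A=(T/z)^NA$ has positive order, and write $\f$ as a polynomial vector plus $z^N\widetilde\f$. Then $\widetilde\f=\bm b+\widetilde A\,\sigma\widetilde\f$, where $\bm b$ is a vector of algebraic power series. Hence
\[
\widetilde\f=\sum_{k\geq0}\widetilde A\,\sigma(\widetilde A)\cdots\sigma^{k-1}(\widetilde A)\,\sigma^k\bm b .
\]
The coefficients of $T,\widetilde A,\bm b$ lie in a number field. By Eisenstein's theorem \cite{BG}, there is $\Delta$ such that $T(\Delta z)/\Delta$, $\widetilde A(\Delta z)$ and $\Delta\bm b(\Delta z)$ have integral coefficients. Then so has $\Delta\widetilde\f(\Delta z)$. In every complex embedding the displayed sum converges uniformly near $0$, which bounds the houses.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
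We take $e=0$ and $z_k=\alpha_k$. Since $\lambda_k\to\infty$ and $\lambda_{k+1}=d\lambda_k+O(1)$, we have $\lambda_k\asymp d^k$. We first show that
\begin{equation}\label{eq:dim}
\dim_{\Qbar}\sum_i\Qbar f_i(\alpha_0)=\dim_{\FF_0}\sum_i\FF_0f_i=:R .
\end{equation}
Let $\g$ be a basis of the space on the right, chosen among the $f_i$, and write $\f=C\g$. By uniqueness, the entries of $C$ are fixed by the automorphisms of $\PP$ over $\C((z))$. So they are algebraic Laurent series. For large $k$,
\[
\f(\alpha_0)=A_k\,\g(\alpha_k),\qquad A_k=A(\alpha_0)\cdots A(\alpha_{k-1})C(\alpha_k),
\]
and $A_k$ is a matrix over $\Qbar$ of rank $R$. So the left side of \eqref{eq:dim} is at most $R$.

Suppose that it is smaller. Then the linear relations among the $f_i(\alpha_0)$ form a space of dimension greater than $m-R$. So some vector $\bm c$ in a fixed basis of that space has $\by_k:=\bm cA_k\neq0$ for infinitely many $k$, while $\by_k\g(\alpha_k)=0$. The value of a fixed algebraic function at $\alpha$ has bounded degree over $\Q(\alpha)$ and height $O(1+h(\alpha))$. Hence $\by_k$ has bounded degree over $K_k$ and height $O(k(1+\max_{j\leq k}h(\alpha_j)))$. Thus \eqref{eq:growth} implies (III). Condition (II) holds by Lemma \ref{lem:tame} and \eqref{eq:system}. This contradicts Theorem \ref{thm:criterion} and proves \eqref{eq:dim}.

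For each $N$, the monomials of degree at most $N$ in $f_1,\ldots,f_m$ satisfy a system with the same properties. So the algebras $\Qbar[\f(\alpha_0)]$ and $\FF_0[\f]$ have the same Hilbert function, and hence the same transcendence degree over their base fields.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:modular}]
Use $z=1/J(q)\in q+q^2\Z[[q]]$ as the variable. Then $T=1/J(q^d)$ and the entries of $A$ are algebraic in $z$, and $T$ has order $d$. Replacing $q_0$ by some $q_0^{d^k}$, we may assume that $q_0$ is as close to $0$ as we wish. It remains to check \eqref{eq:growth}.

By the modular equation, $J(q_0^{d^j})$ is the invariant of an elliptic curve related by an isogeny of degree $d^j$ to a curve with invariant $J(q_0)$. An isogeny of degree $n$ changes the height of the invariant by at most $12\log n+O(1)$ \cite{Pazuki}. So $\max_{j\leq k}h(\alpha_j)=O(k)$.

Let $K$ be a number field containing the Fourier coefficients of $A$. The series $J(q^{d^j})$ and the entries of $A(q^{d^j})$, $j\leq k$, are modular functions for $\Gamma_1(N)\cap\Gamma_0(Nd^k)$. This group has index at most $cd^k$ in $SL_2(\Z)$. So any more than $cd^k$ polynomials over $K$ in these series are linearly dependent over $\C(J)$. Comparing Fourier coefficients, we get a dependence with coprime coefficients in $K[J]$. Evaluating it at $q_0$ shows that $[K_k:\Q]=O(d^k)$.
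\end{proof}

\section{Proof of Theorem \ref{thm:main2}}\label{sec:4}
Let $\omega=\sqrt{1-z}=1-z/2-\cdots$ and define
\[
\kappa=\frac{1+\omega}2,\qquad T=\Bigl(\frac{1-\omega}{1+\omega}\Bigr)^2=\frac{z^2}{16}+\cdots,\qquad\phi=\prod_{k\geq0}\sigma^k\kappa .
\]
Thus $T$ is Landen's transformation and $d=2$. Put $z_k=s_k/a_k^2$. For large $k$ the quotient $b_k/a_k$ is close to $1$, so it equals $\omega(z_k)$, and
\begin{equation}\label{eq:orbit}
a_{k+1}=a_k\kappa(z_k),\qquad z_{k+1}=T(z_k),\qquad M=a_k\phi(z_k).
\end{equation}
The sequence $\lambda_k=-\log|z_k|_p$ satisfies $\lambda_k\asymp2^k$. Each step of \eqref{eq:agm} adjoins one square root. At each place it multiplies $\max(1,|a_k|,|b_k|)$ by at most $\max(1,|2|^{-1})$. Hence
\begin{equation}\label{eq:agmheight}
[\Q(a_0,b_0,\ldots,a_k,b_k):\Q]=O(2^k),\qquad h(a_k,b_k)=O(k).
\end{equation}

Let $\KK$ be the algebraic closure of $\C(z)$ in $\PP$. We first determine the solutions in $\KK$ of the relevant functional equations.

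\begin{lem}\label{lem:hom}
{\rm(i)} The series $\phi$ does not lie in $\KK$.

{\rm(ii)} Let $m\geq1$ and $\alpha\in\C^\times$. If $r-\alpha\kappa^{2m}\sigma r=z^m$ has a solution $r\in\KK$, then $\alpha=1$ and $m\leq2$.
\end{lem}

\begin{proof}
On $\mathcal D=\C\setminus[1,\infty)$ we have $\operatorname{Re}\omega>0$, so $|T|<1$. By Schwarz's lemma, $|T(z)|\leq|z|^2$ in the unit disc. Hence a convergent power series that solves $\phi=\kappa\,\sigma\phi$, or the equation in (ii), extends holomorphically to $\mathcal D$. If it is algebraic, it has a Puiseux expansion in $1-z$ as $z$ tends to $1$ from the left. Note that $1-z=\omega^2$ and $1-T=4\omega/(1+\omega)^2$.

(i) If $\phi\sim c(1-z)^\epsilon$ with $c\neq0$, then $\omega^{2\epsilon}\sim\frac12(4\omega)^\epsilon$ as $\omega\to0$. This is impossible.

(ii) If $\ord r<0$, then the leading term of $\kappa^{2m}\sigma r$ cannot cancel. So $\ord r\geq0$. If $r$ has a least nonintegral exponent $\epsilon$, then the nonintegral exponents of $\kappa^{2m}\sigma r$ are at least $2\epsilon$, and the term in $z^\epsilon$ cannot cancel. So $r$ is a power series, and it converges because it is algebraic. Its expansion $r=\tilde r(1-z)$ at $1$ satisfies
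\[
\tilde r(\omega^2)-\alpha\Bigl(\frac{1+\omega}2\Bigr)^{2m}\tilde r\Bigl(\frac{4\omega}{(1+\omega)^2}\Bigr)=(1-\omega^2)^m .
\]
The same argument, with the roles of the two terms exchanged, shows that $\tilde r$ is a power series. So $r$ is holomorphic near the closed unit disc.

It follows that $z^m+\alpha\kappa^{2m}r(T)$ is a holomorphic function of $\omega$ near the closed half-plane $\operatorname{Re}\omega\geq0$, where it is $O(1+|\omega|^{2m})$. Near $\omega=0$ it equals $\tilde r(\omega^2)$, so it extends to an even entire function. Hence $r$ is a polynomial in $z$ of degree at most $m$. The form $R(A,B)=A^mr(1-B/A)$ then satisfies the polynomial identity
\begin{equation}\label{eq:R}
R(X^2,Y^2)-\alpha R\bigl((X+Y)^2/4,\,XY\bigr)=(X^2-Y^2)^m .
\end{equation}
If $r(0)=0$, comparing lowest terms gives $r=z^m$, and then $\sigma r=0$, which is absurd. So $r(0)\neq0$, and the constant terms give $\alpha=1$.

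Replacing $Y$ by $-Y$ in \eqref{eq:R}, and exchanging $X$ and $Y$, we obtain
\begin{equation}\label{eq:sym}
R(A,B)=R(A-B,-B),\qquad R(A,B)-R(B,A)=(A-B)^m-(B-A)^m .
\end{equation}
Let $m$ be odd. Then $R(A,B)-R(B-A,-A)=2(A-B)^m$. The substitution $(A,B)\mapsto(B-A,-A)$ has order $3$. Summing over an orbit gives $(A-B)^m+B^m-A^m=0$, so $m=1$.

Let $m$ be even. Then $R$ is symmetric and even, and \eqref{eq:sym} gives
\[
R(A,A-B)=R(B,B-A)=R(A-B,-B)=R(A,B).
\]
So \eqref{eq:R} at the point $((X+Y)/2,(X-Y)/2)$ reads
\[
R\bigl((X+Y)^2/4,\,XY\bigr)-4^{-m}R(X^2,Y^2)=(XY)^m .
\]
Adding this to \eqref{eq:R}, we get $(1-4^{-m})R(A,B)=(A-B)^m+(AB)^{m/2}$. If $m\geq4$, the coefficient of $A^{m-1}B$ on the right is $-m$, and it becomes $-m/2$ when $B$ is replaced by $A-B$. Hence $m=2$.
\end{proof}

We apply Section \ref{sec:3} with $e=1$. Fix a transcendental number $\mu\in\C$ and put $w=\mu/\phi$. Then $\sigma w=\kappa w$, and $w$ is transcendental over $\KK$.

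\begin{lem}\label{lem:conditions}
Condition {\rm(I)} holds, and $(z_k,a_k)$ is free along some subsequence.
\end{lem}

\begin{proof}
For a nonzero $P\in\C[z,v]$, write $P(z,w)=P_0(z)\prod(w-\eta_i)$ with $\eta_i\in\KK$. Each factor is nonzero. Lemma \ref{lem:zero}, applied with $e=0$ to the pair $1,w$, bounds its order by a fixed power of $2+\deg P$. This proves (I).

Theorem \ref{thm:general} applies to $\phi$ by \eqref{eq:agmheight}. So $M$ is transcendental, by \eqref{eq:orbit} and Lemma \ref{lem:hom}(i).

Suppose that no subsequence is free. Then for every large $k$ there is a nonzero $Q_k\in\Z[z,v]$ with $t(Q_k)\leq2^{k/10}$ and $Q_k(z_k,a_k)=0$. We may assume that $z$ does not divide $Q_k$. Since $|a_k-M|_p=O(|z_k|_p)$, we have $\log|Q_k(0,M)|_p\leq-\lambda_k/2$. So $Q_k(0,v)$ has a root $\theta_k$ with
\[
\log|M-\theta_k|_p\leq-c\,2^{9k/10},\qquad c>0.
\]
The degree and height of $\theta_k$ are at most $2^{k/10}$. If $\theta_k\neq\theta_{k+1}$, Liouville's inequality gives $\log|\theta_k-\theta_{k+1}|_p\geq-O(2^{3k/10})$. Hence $\theta_k$ is eventually constant and equal to $M$, a contradiction.
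\end{proof}

We now define the functions whose values occur in Theorem \ref{thm:main2}. Let $\alpha$ run over a finite subset of $\Qbar^\times$ containing $1$, let $\beta$ run over a finite subset of $\mathcal B$ containing $0$, and let $0\leq l,m\leq L$, where $L\geq1$. Put
\[
\varepsilon_{\alpha l}(k)=\frac{d^l}{dx^l}x^k\Big|_{x=\alpha},\qquad
\rho_{\beta m}(X)=m!\Bigl(\frac X{1-\beta X}\Bigr)^{m+1},\qquad
\psi_k=\sigma^k(z)\prod_{j<k}\sigma^j(\kappa)^2 .
\]
The sequences $\varepsilon_{\alpha l}$ form a basis of a $\C$-space $\mathcal E$ that is stable under shifts of $k$. The rational functions $\rho_{\beta m}$ form a basis of a $\C$-space $\mathcal R$. Define a linear map $S$ on $\mathcal E\otimes\mathcal R$, and series $g_\beta$ for $\beta\neq0$, by
\[
S(\varepsilon\otimes\rho)=\sum_{k\geq0}\varepsilon(k)\rho(v^2\psi_k),\qquad g_\beta=\prod_{k\geq0}(1-\beta v^2\psi_k).
\]

We have $\kappa(16z)\in1+4z\Z[[z]]$ and $T(16z)\in16z^2\Z[[z]]$. So $\psi_k(16z)\in z^{2^k}\Z[[z]]$. Also $\psi_k(z)=O(|z|^{2^k})$ uniformly for complex $|z|\leq1/2$. The coefficient of $z^j$ in our series has degree at most $2j$ in $v$, and all their conjugates converge for $|v|\leq2$ and $z$ near $0$. Hence $S(\varepsilon_{\alpha l}\otimes\rho_{\beta m})$ and $g_\beta$ are tame, and so is $v\phi$.

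Under the substitution $v=w$, the series $v\phi$ becomes $\mu$, and $v^2\psi_k$ becomes $\sigma^ks$, where $s=w^2z$. Put $\LL=\KK(w)$, whose algebraic closure is $\FF$. The computation behind \eqref{eq:telescope} gives
\begin{equation}\label{eq:two}
S(1\otimes X^m)=R_m(w^2,w^2-s)-R_m(\mu^2,\mu^2)\in\LL\qquad(m=1,2).
\end{equation}
Let $\f$ be the vector of the series $S(\varepsilon_{\alpha l}\otimes\rho_{\beta m})$ other than these two, followed by the $g_\beta$.

\begin{lem}\label{lem:functions}
The entries of $\f$ are algebraically independent over $\FF$.
\end{lem}

\begin{proof}
We have $g_\beta=(1-\beta s)\sigma g_\beta$ and
\begin{equation}\label{eq:Sshift}
\sigma S(\varepsilon\otimes\rho)\equiv S(\varepsilon(\cdot-1)\otimes\rho)\pmod\LL .
\end{equation}
So Lemma \ref{lem:KO} applies, if we order the sums by increasing $l$. We must exclude its two alternatives.

Since $w$ is transcendental over $\KK$, each element of $\LL$ has a Laurent expansion in $\KK((w))$. Since $\sigma(rw^j)=\sigma(r)\kappa^jw^j$, the map $\sigma$ acts on this expansion term by term. Let $\rho=\sum_{m\geq1}\rho_mX^m$ be a rational function. Taking the terms in $w^{2m}$ and using Lemma \ref{lem:hom}(ii), we see that
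\begin{equation}\label{eq:cob}
R\in\LL,\quad R-\alpha\sigma R=\rho(s),\quad\rho\neq0\quad\Longrightarrow\quad\alpha=1,\quad\rho\in\C X+\C X^2 .
\end{equation}

Suppose that $g=\prod g_\beta^{\nu_\beta}$ lies in $\LL$. The derivation $\partial=w\,d/dw$ of $\LL$ over $\KK$ commutes with $\sigma$. So $R=\partial g/g$ satisfies
\[
R-\sigma R=-2\sum_\beta\frac{\nu_\beta\beta s}{1-\beta s}.
\]
By \eqref{eq:cob}, all $\nu_\beta$ vanish.

It remains to prove that $Z=S^{-1}(\LL)$ equals $Z_0=1\otimes(\C X+\C X^2)$. By \eqref{eq:Sshift}, $Z$ is stable under the shift. If $Z\neq Z_0$, the shift has an eigenvector in $Z/Z_0$. It is represented either by $\alpha^k\otimes\rho$ with $\alpha\neq1$ and $\rho\neq0$, or by $1\otimes\rho+k\otimes\rho'$ with $\rho'=\rho'_1X+\rho'_2X^2$. Let $R\in\LL$ be the image of this representative under $S$.

In the first case $R-\alpha\sigma R=\rho(s)$, contrary to \eqref{eq:cob}. In the second case
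\[
R-\sigma R=\rho(s)+\sigma S(1\otimes\rho').
\]
For $m=1,2$, let $R^{(m)}$ be the term in $w^{2m}$ of $R$. By \eqref{eq:two},
\[
R^{(m)}-\sigma R^{(m)}=\rho_ms^m+\rho'_m\,\sigma R_m(w^2,w^2-s).
\]
Read this in $\PP$. The right side is a power series with constant term $\rho'_mR_m(\mu^2,\mu^2)$. So $\ord R^{(m)}\geq0$, and the left side has constant term $0$. Hence $\rho'=0$. Now \eqref{eq:cob} shows that the representative lies in $Z_0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
Let $\bm\xi$ be the vector of the numbers
\[
\frac{\partial^{l+m}H}{\partial x^l\partial y^m}(\alpha,\beta)=\sum_{j\geq0}\varepsilon_{\alpha l}(j)\rho_{\beta m}(s_j)\qquad\text{and}\qquad G(\beta)
\]
that correspond to the entries of $\f$. Suppose that $P(M,\bm\xi)=0$ for a nonzero polynomial $P$ over $\Q$.

For large $k$ we have $a_k^2\psi_j(z_k)=s_{k+j}$ by \eqref{eq:orbit}. Hence $G(\beta)=g_\beta(z_k,a_k)\prod_{j<k}(1-\beta s_j)$, and by Leibniz's rule
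\begin{align*}
\sum_{j\geq0}\varepsilon_{\alpha l}(j)\rho_{\beta m}(s_j)
={}&\sum_{j<k}\varepsilon_{\alpha l}(j)\rho_{\beta m}(s_j)\\
&+\sum_{i=0}^l\binom li\varepsilon_{\alpha,l-i}(k)\,S(\varepsilon_{\alpha i}\otimes\rho_{\beta m})(z_k,a_k).
\end{align*}
The two series omitted from $\f$ take the values $R_m(a_k^2,b_k^2)-R_m(M^2,M^2)$, $m=1,2$. Therefore
\[
(M,\bm\xi)=\Phi_k\bigl(M,\f(z_k,a_k)\bigr),
\]
where $\Phi_k$ is a triangular polynomial map of degree at most $4$. It is an automorphism, since its diagonal coefficients $1$, $\alpha^k$ and $\prod_{j<k}(1-\beta s_j)$ are nonzero.

So $P\circ\Phi_k$ is a nonzero polynomial of degree at most $4\deg P$. Let $\by_k$ be its vector of coefficients, and let $\g$ be the vector of monomials of degree at most $4\deg P$ in $v\phi$ and the entries of $\f$. Since $M=a_k\phi(z_k)$,
\begin{equation}\label{eq:final}
\sum_iy_{ik}\,g_i(z_k,a_k)=0\qquad\text{for all large }k.
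\end{equation}

We check the hypotheses of Theorem \ref{thm:criterion} with $\bv_k=a_k$. Lemma \ref{lem:conditions} gives (I), and (IV) along a subsequence. By \eqref{eq:agmheight}, the point $(z_k,a_k,\by_k)$ has degree $O(2^k)$ and height $O(k^2)$. As $\lambda_k\asymp2^k$, this gives (III).

For (II), the $g_i$ are tame, and their $\FF$-span is $\sigma$-stable by the functional equations of $\f$. The field $\Q(z,w,\mu)=\Q(z,\phi,\mu)$ has transcendence degree $3$, so $\mu\in\FF$ is transcendental over $\FF_0$. By Lemma \ref{lem:functions}, $\mu$ and the entries of $\f$ are therefore algebraically independent over $\FF_0$. Hence the $g_i$ are linearly independent over $\FF_0$.

Thus \eqref{eq:final} contradicts Theorem \ref{thm:criterion}.
\end{proof}

\end{document}
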